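\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}

\def\R{\mathbb{R}}
\def\mc{\mathcal}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\newcommand{\Dec}{\operatorname{Dec}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Polylogarithmic decoupling for the paraboloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in every dimension, the critical $\ell^2$ decoupling constant for the $R^{-1}$ neighborhood of the paraboloid is at most a power of $\log R$.
\end{abstract}

\maketitle

\section{Introduction}
Fix $d \geq 1$, and put $n := d+1$ and $p := 2(d+2)/d$. A \emph{cube of scale $t$} is a dyadic cube $\tau \subset [0,1)^d$ of side $2^{-t}$. We denote its center by $c_\tau$ and set
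\[
\Box_\tau(A) := \{(\xi,\eta) \in \R^d \times \R : |\xi - c_\tau|_\infty \leq A2^{-t},\ |\eta - |\xi|^2| \leq A4^{-t}\}, \qquad \Box_\tau := \Box_\tau(3/2).
\]
For an integer $T \geq 2$, let $\Dec_q(T)$ be the least constant for which
\begin{equation}\label{dec}
\Big\|\sum_\theta f_\theta\Big\|_{L^q(\R^n)} \leq \Dec_q(T)\Big(\sum_\theta \|f_\theta\|_{L^q(\R^n)}^2\Big)^{1/2}
\end{equation}
whenever $\theta$ runs over the cubes of one scale $t \leq T$ and $\widehat{f_\theta}$ is supported in $\Box_\theta$. The usual parameter is $R = 4^T$. At the critical exponent,
\[
T^{1/p} \lsm \Dec_p(T) \leq C_\vep 2^{\vep T}.
\]
The lower bound comes from the major arcs of Weyl sums \cite{B93}, and the upper bound is the theorem of Bourgain and Demeter \cite{BD}. The question is which of the two is closer to the truth.

For $d = 1$, Guth, Maldague and Wang \cite{GMW} proved that $\Dec_6(T) \leq T^C$. The optimal power has recently been found for $d=1$ in \cite{Par} and for $d = 2$ in \cite{Three}. For $d \geq 3$, Wei \cite{Wei} found the optimal logarithm in the Strichartz estimate on the standard torus. That argument reduces the frequencies modulo primes and so does not apply to \eqref{dec}. To our knowledge, no bound for $\Dec_p(T)$ by a power of $T$ has been available for any $d \geq 3$. We prove such a bound in all dimensions.

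\begin{thm}\label{main}
For every $d \geq 1$ there is a constant $C_d$ such that $\Dec_p(T) \leq T^{C_d}$ for all $T \geq 2$.
\end{thm}

We deduce Theorem \ref{main} from a description of the functions for which \eqref{dec} is nearly sharp. A \emph{configuration} consists of a sum $f = \sum_\theta f_\theta$ as in \eqref{dec}, a measure $\nu$ of total mass $|\nu| \leq 1$ on the centers $c_\theta$, and a number $V>0$, such that
\[
\|f_\theta\|_\infty \leq \nu(\theta)^{1/2}, \qquad \|f_\theta\|_1 \leq V\nu(\theta)^{1/2}.
\]
Thus $\|f\|_q \leq \Dec_q(T)|\nu|^{1/2}V^{1/q}$ and $|f| \leq 2^{dT/2}$. For $t \geq 0$ put
\[
\psi_\theta(t) := -\log \nu(\tau), \quad \text{where $\tau$ is the cube of scale $t$ containing $c_\theta$.}
\]
The next theorem is about sequences, whose index we suppress. We write $X \lap Y$ for $X \leq 2^{o(L)}Y$.

\begin{thm}\label{inverse}
Let $d \geq 2$. Consider a sequence of configurations, numbers $L$, $\alpha$, $q \leq p$, and measurable sets $U$, such that $q \to q_* > 2$ and
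\[
\log T = o(L), \qquad \Dec_q(T) \lap 1, \qquad |f| \geq \alpha \geq 2^{2dL} \text{ on } U, \qquad \alpha^q|U| \gap V.
\]
Then $q_* = p$. Along a subsequence there are a scale $t$ and a cube $\theta$ with $f_\theta \neq 0$ such that
\begin{enumerate}[(a)]
\item $\psi_\theta(t) = o(L)$, and $\psi_\theta(t+j) \geq dj - o(L)$ uniformly for $0 \leq j \leq L$;
\item if $t = o(L)$, then a subset of $U$ of measure $\gap |U|$ meets each ball of radius $2^L$ in measure $\lap 1$.
\end{enumerate}
\end{thm}

In words, after one parabolic rescaling a near extremizer has a frequency set of full dimension and is large only at isolated points. Such a function can be decoupled in $O(\log T)$ steps, each losing a constant factor. This is done in Section \ref{sec:deduce}. Because we pass to limits, we do not obtain a numerical value for $C_d$.

Sections \ref{sec:prune}--\ref{sec:sp} contain the proof of Theorem \ref{inverse}. We prune $f$ at many scales, chosen so that the same amount of constructive interference occurs between consecutive ones. A high/low argument and the multilinear Kakeya inequality show that the accumulated interference is a concave function of the scale. A sum-product argument then shows that its slope is as large as possible. The main difficulty is that $L$ may be far smaller than $T$, so losses of the form $R^\vep$ cannot be afforded anywhere. In particular we need a projection theorem for sets whose codimension tends to zero (Proposition \ref{proj}).

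Pruning and the high/low decomposition of a square function come from \cite{GMW}. The alternation of multilinear Kakeya with local orthogonality comes from \cite{BCT, BD}. Section \ref{sec:sp} follows Bourgain's passage from projections to sums and products \cite{B10} and uses the gap argument of Guth, Katz and Zahl \cite{GKZ}. Multilinear Kakeya and discretized projections were also combined in \cite{Tori}, for an endpoint maximal estimate on the torus.

Logarithms are to base $2$. The constants $c$, $C$ and those implicit in $\lsm$ may depend on $d$ and on the decay exponents of weights. We write $x = (x',x_n) \in \R^d \times \R$ and call a set \emph{horizontal} if $x_n$ is constant on it. A \emph{disc} is a horizontal $d$-dimensional ball. A family of cubes \emph{lies in} a slab if their centers do.

\section{Some basic tools}\label{sec:basic}
\subsection{Tubes, weights and rescaling}
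For $\tau$ of scale $t$ let $v_\tau := (-2c_\tau,1)$, and let $\|\cdot\|_\tau$ be the norm with unit ball
\[
\tau^* := \{x : |x' + 2x_nc_\tau|_\infty \leq 2^t,\ |x_n| \leq 4^t\}.
\]
Put $\phi_\tau := |\tau^*|^{-1}(1+\|x\|_\tau)^{-A}$, with $A = 10n$ unless stated otherwise. A positive function $w$ is \emph{$(\tau,A)$-tempered} if $w(x+y) \lsm (1+\|y\|_\tau)^Aw(x)$. Let $P_\tau$ be a smooth Fourier multiplier adapted to $\Box_\tau$, supported there, and equal to $1$ on $\Box_\tau(1)$. If $\sigma \subsetneq \tau$, then $\Box_\sigma \subset \Box_\tau(1)$ and $\|x\|_\sigma \lsm \|x\|_\tau$. If $\widehat u$ is supported in $\Box_\tau$, then $|u|^2 \lsm \phi_\tau * |u|^2$.

We use the following standard facts freely. Parabolic rescaling maps $\tau$ to $[0,1)^d$ and preserves all these notions. Replacing $3/2$ by a larger constant changes $\Dec_q(T)$ by a bounded factor, as one sees by passing to a slightly coarser scale. Hence \eqref{dec} can be interpolated, and it can be localized, with rapidly decaying tails, to cubes of side at least $4^t$.

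Suppose that $\widehat{u_\tau}$ is supported in $\Box_\tau$ for each $\tau$ of scale $t$, and let $\rho = 2^t$. The Stein--Tomas inequality says that $\|h\|_p \lsm \rho^{-1/2}\|h\|_2$ if $\widehat h$ is supported within $O(1/\rho)$ of the truncated paraboloid. With local orthogonality, it gives
\begin{equation}\label{ST}
\int_{B(x,2\rho)}\Big|\sum_\tau u_\tau\Big|^p \lsm \rho^{d+2}\Big(\sum_\tau \phi_\tau*|u_\tau|^2(x)\Big)^{p/2}.
\end{equation}

\begin{lem}\label{normal}
Let $2 \leq q \leq p$ and $K \geq 1$. If $\|f\|_q \leq KV^{1/q}$ for all configurations, then $\Dec_q(T) \lsm T^2K$.
\end{lem}
\begin{proof}
After localizing and coarsening the scale by $O(1)$, it suffices to bound $\sum f_\theta$ on a ball of radius $4^T$ when $f_\theta = P_\theta f_\theta$ and $\sum\|f_\theta\|_q^2 = 1$. Bernstein's inequality gives $|f_\theta| \lsm 1$. Cut each $f_\theta$ along its dyadic level sets and apply $P_\theta$ to the pieces. Those of height or $L^q$ norm below $2^{-CT}$ contribute $O(1)$. Sort the others into $O(T^2)$ classes according to their height and the measure of the level set. Each class is a multiple of a configuration with $\nu$ uniform, and contributes $O(K)$.
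\end{proof}

\subsection{Quoted results}
The first result is a weak form of the lossless decoupling theorem in the recent preprint \cite{Lossless}. We do not reprove it. Any one exponent above $2$ is enough for us.

\begin{thm}[\cite{Lossless}]\label{lossless}
For every $d$ there is $q_0 \in (2,p)$ such that $\sup_T \Dec_{q_0}(T) < \infty$.
\end{thm}

Next is the endpoint multilinear Kakeya theorem. The form below follows from the one for tubes by approximation.

\begin{thm}[Guth \cite{Guth}]\label{MK}
For $1 \leq m \leq n$, let $F_m$ be a finite sum of nonnegative continuous functions, each constant along a direction within a small angle $c_n$ of the $m$th coordinate axis. Then
\[
\int_{[-1,1]^n}\prod_{m}F_m^{1/d} \lsm \prod_m\Big(\int_{[-C,C]^n}F_m\Big)^{1/d}.
\]
\end{thm}

Let $\mc N_\delta$ denote the $\delta$-covering number and $\pi_v$ the orthogonal projection onto $v^\perp$.

\begin{thm}[He {\cite[Theorem 1]{He}}]\label{He}
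Given $0<\sigma<n$ and $\kappa>0$, there is $\vep>0$ such that the following holds for small $\delta$. Let $A \subset B(0,1)$ and let $\mu$ be a probability measure on $S^{n-1}$. Suppose that for all $\rho \geq \delta$, all $x$, and all unit vectors $e$,
\[
\mc N_\delta(A) \geq \delta^{-\sigma+\vep}, \quad \mc N_\delta(A \cap B(x,\rho)) \leq \delta^{-\vep}\rho^\kappa \mc N_\delta(A), \quad \mu\{|v\cdot e| \leq \rho\} \leq \delta^{-\vep}\rho^\kappa.
\]
Then for $v$ outside a set of measure at most $\delta^\vep$, we have $\mc N_\delta(\pi_vA') \geq \delta^{-\sigma d/n-\vep}$ for every $A' \subset A$ with $\mc N_\delta(A') \geq \delta^\vep\mc N_\delta(A)$.
\end{thm}

\subsection{Two lemmas}
Put $s_0 := q_0/2$. The first lemma is proved by the induction used for refined decoupling in \cite{GIOW}.

\begin{lem}\label{weighted}
Let $f_\theta$ be as in \eqref{dec}, with $\theta$ in any subfamily, and let $\omega_\theta$ be $(\theta,A)$-tempered. Then
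\[
\int\Big|\sum_\theta f_\theta\Big|^{q_0}\Big(\sum_\theta\omega_\theta\Big)^{1-s_0} \leq T^{C_A}\sum_\theta\int|f_\theta|^{q_0}\omega_\theta^{1-s_0}.
\]
\end{lem}
\begin{proof}
Let $T'$ be the scale of the $\theta$, and write $f_\tau$, $\omega_\tau$ for the sums over $\theta \subset \tau$. Given $\tau$ of scale $t<T'$, let $t' = \lceil (t+T')/2\rceil$. Tile $\R^n$ by translates of
\[
\{|x'+2x_nc_\tau|_\infty \leq 2^{2t'-t},\ |x_n| \leq 4^{t'}\}.
\]
Under rescaling this box becomes a cube of side $\sim 4^{t'-t}$. It lies in $C\theta^*$ for each $\theta \subset \tau$, so the weights are essentially constant on each tile. On each tile use Theorem \ref{lossless} to decouple $f_\tau$ into cubes $\sigma$ of scale $t'$, and then use H\"older's inequality $(\sum a_\sigma)^{s_0} \leq \omega_\tau^{s_0-1}\sum\omega_\sigma^{1-s_0}a_\sigma^{s_0}$. The tails can be summed because the weights are tempered. We get
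\[
\int|f_\tau|^{q_0}\omega_\tau^{1-s_0} \leq C_A\sum_{\sigma \subset \tau}\int|f_\sigma|^{q_0}\omega_\sigma^{1-s_0}.
\]
After $O(\log T)$ such steps we reach scale $T'$.
\end{proof}

The second lemma is an instance of Christ's method of refinements \cite{Christ}.

\begin{lem}\label{refine}
Let $\ell_1,\dots,\ell_m$ be segments centered at the origin, and let $Z$ be a Borel set with $|Z+\ell_i| \leq M$ for each $i$. Let $\mu$ be a probability measure on $\ell_1+\dots+\ell_m$ and let $\sigma>0$. Then for all $x \in Z$ outside a set of measure $2m\sigma M$, there is $y \in x+2(\ell_1+\dots+\ell_m)$ with $\mu(Z-y) \geq (\sigma/2)^m$.
\end{lem}
\begin{proof}
Let $\mu_i$ be normalized length on $\ell_i$. Put $Z_0 = Z$ and $Z_i = \{x \in Z_{i-1} : \mu_i*1_{Z_{i-1}}(x)>\sigma\}$. Cut each line parallel to $\ell_i$ into intervals half as long as $\ell_i$. An interval that meets $Z_{i-1}\setminus Z_i$ lies in $Z+\ell_i$, and $Z_{i-1}$ has density at most $2\sigma$ in it. So $|Z_{i-1}\setminus Z_i| \leq 2\sigma M$. On $Z_m$ we have $\mu_1*\dots*\mu_m*1_Z \geq \sigma^m$. Finally $\mu_1*\dots*\mu_m \leq 2^m\widetilde\mu*\mu$, where $\widetilde\mu$ is the same convolution for the segments $2\ell_i$.
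\end{proof}

\section{Theorem \ref{inverse} implies Theorem \ref{main}}\label{sec:deduce}
We argue by induction on $d$. The case $d=1$ of Theorem \ref{main} is \cite{GMW}. From now on $d \geq 2$, and Theorem \ref{main} is assumed in dimension $d-1$. This assumption will be used in proving Theorem \ref{inverse}.

\subsection{Subcritical exponents}
Let $q_*$ be the supremum of those $q \leq p$ for which $\Dec_q(T) \leq T^{C_q}$ for all $T$. Then $q_* \geq q_0$, and by interpolation such a bound holds for $2 \leq q<q_*$. Suppose that $q_*<p$. Lemma \ref{normal} and the bound $\|f\|_2^2 \lsm V$ then give sequences $q' \downarrow q_*$ and $m \to \infty$, configurations, and sets $U = \{|f| \geq \alpha\}$ with $\alpha \geq 1$ and $\alpha^{q'}|U| \geq T^mV$. Since $\alpha^2|U| \lsm V$, we have $\log T = o(\log\alpha)$. Theorem \ref{inverse} applies with $L = (\log\alpha)/2d$ and $q \uparrow q_*$ slowly, and gives a contradiction.

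So $q_*=p$. Hence for each $\vep>0$, each $\alpha \geq 1$ and each configuration,
\begin{equation}\label{subcrit}
\|\min(|f|,\alpha)\|_p \leq T^{C_\vep}\alpha^\vep V^{1/p}.
\end{equation}
Also, interpolation with $L^\infty$ shows that
\begin{equation}\label{few}
\text{\eqref{dec} holds for $q=p$ with constant $T^{C_\vep}M^\vep$ if at most $M$ of the $f_\theta$ are nonzero.}
\end{equation}

\subsection{A recursion with bounded losses}
Put $D := \Dec_p(T)$ and $H := \log(DT)$. For an integer $L \geq 1$, let $\Omega_L(\nu)$ be the maximum of $2^{t/2}\nu(\tau)$ over cubes $\tau$ of scale $t \leq L$. Define
\[
K(L) := \sup V^{-1/p}\|\min(|f|,2^{12dL})\|_p,
\]
the supremum being over configurations with $|\nu|\,\Omega_L(\nu)^{2/d} \leq 1$. Clearly $K(L) \leq D$.

\begin{prop}\label{rec}
There are constants $C$ and $C_0$, depending only on $d$, such that for $L \geq C_0H$,
\[
K(L) \leq \tfrac12K(L+1) + CK(\lceil 0.99L\rceil) + C.
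\]
\end{prop}

Assume this for now. Choose $b$ with $C(0.995)^b \leq 1/8$, and increase $C_0$ so that $C_0 \geq 200+3b$. Let $L_*$ maximize $K(L)L^{-b}$. If $L_* \geq C_0H$, the proposition gives $K(L_*) \leq \frac78K(L_*)+C$. Otherwise we bound $K(L_*)$ by \eqref{subcrit}. In both cases, for all $\vep>0$ and $L \geq 1$,
\begin{equation}\label{Kbound}
K(L) \leq T^{C_\vep}2^{\vep H}L^b.
\end{equation}

Call a scale $t$ \emph{$L$-good} for $\theta$ if $\psi_\theta(t+j) \geq \psi_\theta(t)+j/2$ for $0 \leq j \leq L$. Suppose that this holds whenever $f_\theta \neq 0$, and let $1 \leq L' \leq L$. For $\tau$ of scale $t$ put $f_\tau = \sum_{\theta\subset\tau}f_\theta$. Then $\nu(\tau)^{-1/2}f_\tau$ rescales to a configuration allowed in the definition of $K(L')$; its measure is $\nu/\nu(\tau)$, restricted to the $\theta$ that occur. Let $b_\tau$ be the restriction of $f_\tau$ to $\{|f_\tau|>2^{12dL'}\nu(\tau)^{1/2}\}$, and let $u_\tau = P_\tau(f_\tau-b_\tau)$. Since $12d(p-2) = 48$,
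\begin{equation}\label{split}
f = \sum_\tau u_\tau+\sum_\tau P_\tau b_\tau, \qquad \|u_\tau\|_p \lsm K(L')\nu(\tau)^{1/2}V^{1/p}, \qquad \|b_\tau\|_2^2 \leq D^p2^{-48L'}\nu(\tau)V.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Take a configuration. By increasing $\nu$ we may assume $|\nu|=1$. Let $k = C_1H$, where $C_1$ is a large constant depending only on $d$. We claim that
\begin{equation}\label{level}
\alpha^p|\{|f|>\alpha\}| \leq T^{C_\vep}2^{\vep H}V \qquad \text{for } 2^{6dk} \leq \alpha \leq 2^{dT/2}.
\end{equation}
Smaller values of $|f|$ are controlled by \eqref{subcrit}. So \eqref{level} and Lemma \ref{normal} give $D \leq T^C(DT)^{1/2}$ once $\vep$ is small, which proves the theorem.

Let $L = \lceil(\log\alpha)/6d\rceil$. For $f_\theta \neq 0$, let $r_\theta(t)$ be the least $j \leq L$ with $\psi_\theta(t+j)<\psi_\theta(t)+j/2$, and let $r_\theta(t) = L+1$ if there is none. Let $r$ be the maximum of $r_\theta(t)$ subject to $\psi_\theta(t) \leq k$, and let $t$ be the first such scale attaining it. The pair $(t,r)$ sorts the $\theta$ into $O(T^2)$ classes. It suffices to estimate the set $U$ on which the sum over one class exceeds $\alpha/CT^2$.

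Suppose that $r = L+1$. Use \eqref{split} with $L'=L$. At most $2^k$ cubes $\tau$ occur, so \eqref{few} and \eqref{Kbound} give the required bound for $\sum u_\tau$. Orthogonality gives $\|\sum P_\tau b_\tau\|_2^2 \lsm D^p\alpha^{-2(p-2)}V$, and this suffices because $\alpha^{p-2} \geq (DT)^{24}$.

Suppose that $r \leq L$. We show that $\alpha^p|U| \leq V$ if $C_1$ is large. If not, there is a sequence of counterexamples with $H = o(k)$. Apply Theorem \ref{inverse} with $q=p$ and with $L_1 := 2\max(k,r)$ in place of $L$. We obtain $\theta$ in the class and a scale $t'$ with
\[
\psi_\theta(t') = o(L_1), \qquad \psi_\theta(t'+j) \geq dj-o(L_1) \quad (0 \leq j \leq L_1).
\]
Let $t''$ minimize $\psi_\theta(u)-u/2$ on $[t',t'+L_1]$. Then $t''-t'$ and $\psi_\theta(t'')$ are $o(L_1)$, and $r_\theta(t'')>r$. By the maximality of $r$ we have $\psi_\theta(t'')>k$. Thus $k = o(L_1)$ and $r = L_1/2$. Now $\psi_\theta(t) \leq k$ forces $t \leq t'+o(r)$, while $\psi_\theta(t+j) \geq j/2$ for $j<r$ forces $t' \leq t+o(r)$. Therefore $\psi_\theta(t+r) \geq dr-o(r)$. This contradicts $\psi_\theta(t+r)<k+r/2$.
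\end{proof}

\subsection{Proof of Proposition \ref{rec}}
Take a configuration allowed in $K(L)$. Write $\Omega = \Omega_L(\nu)$, $L' = \lceil0.99L\rceil$ and $\widetilde f = \min(|f|,2^{12dL})$; this truncation is subadditive. A contribution to $\|\widetilde f\|_p$ is \emph{acceptable} if it is $O((K(L')+1)V^{1/p})$. We may assume $|\nu| \geq D^{-2}$. Then $\Omega \leq D^d$, so $\psi_\theta(t) \geq t/2-dH$ for $t \leq L$. Let $\eta>0$ be a small constant, and let $C_0$ be large in terms of $\eta$.

\emph{Step 1: discarding.} Suppose that a subsum of $f$ has modulus at least $\alpha \geq 2^{6dL}$ on a set $U$ with $\alpha^p|U| \geq V/T$. Then some $\theta$ in the subsum satisfies
\begin{equation}\label{light}
\psi_\theta(3L) \geq (3d-\eta)L,
\end{equation}
and $U$ meets more than $2^{-\eta L}|U|$ cubes of the grid of side $2^{3L}$. Indeed, a sequence of counterexamples with $H = o(L)$ would contradict Theorem \ref{inverse} with $3L$ in place of $L$, since our lower bound for $\psi_\theta$ forces $t = o(L)$ there.

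For any subsum, the region where its modulus is at most $2^{12dL'}$ is acceptable, and the rest consists of $O(T)$ dyadic level sets. So the sum over those $\theta$ that violate \eqref{light} is acceptable. Remove it from $f$. From each dyadic level set of the new $f$ above $2^{12dL'}$, discard its part in those grid cubes where it has measure at least $2^{\eta L}$. This too is acceptable by the last paragraph. From what remains of $\{|f|>2^{12dL'}\}$, discard its part in those unit cubes where it has measure below $2^{-\eta L}$. By Bernstein's inequality, $|f|^p$ has integral $\lsm 2^{-\eta L}D^pV \leq V$ there. We are left with a bounded set $U$ such that
\begin{equation}\label{sparse}
|U \cap B(x,2^{3L})| \leq 2^{2\eta L} \text{ for all } x, \qquad |U \cap B(x,2^{L/2})| \geq 2^{-\eta L} \text{ for } x \in U.
\end{equation}

\emph{Step 2: choosing a scale.} Call an integer $t \in [L/2,L]$ \emph{good for $x \in U$} if
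\[
|U \cap B(x,2^{t+j})| \leq 2^{j/4d}|U \cap B(x,2^t)| \qquad (0 \leq j \leq 2L).
\]
The bad scales are covered, greedily, by disjoint intervals $[t,t+j)$ for which this inequality fails. By \eqref{sparse} there are $O(\eta L)$ bad scales.

Next let $b(\theta)$ count the $i<3L$ with $\psi_\theta(i+1)-\psi_\theta(i)<1$. The same covering shows that at most $2b(\theta)$ scales $t \leq L$ fail to be $L$-good for $\theta$. A probability vector $(\pi_i)$ of length $2^d$ satisfies $\sum(2^{-d}\pi_i)^{1/2} \leq 1$, and the sum is at most $2^{-c}$ if some $\pi_i>1/2$. Applying this at each scale gives
\[
\sum_\theta\nu(\theta)\,2^{(\psi_\theta(3L)-\psi_\theta(0)-3dL)/2+cb(\theta)} \leq |\nu|.
\]
Under \eqref{light} the exponent is at least $cb(\theta)-\eta L$. Hence $\sum\nu(\theta)b(\theta) \lsm \eta L|\nu|$, the sum being over the remaining $\theta$.

By averaging we find $t \in [L/2,L]$ with two properties. The set $U'$ of points for which $t$ is good carries at least half of $\int_U\widetilde f^{\,p}$. The remaining $\theta$ for which $t$ is not $L$-good have total mass $O(\eta)|\nu|$. Let $f'$ be the sum over these $\theta$. Since $\Omega_{L+1} \leq \sqrt2\,\Omega_L$, the function $4f'$ is allowed in $K(L+1)$ if $\eta$ is small. Therefore
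\[
\|\widetilde f\|_{L^p(U)} \leq \tfrac12K(L+1)V^{1/p}+2\|\widetilde{f-f'}\|_{L^p(U')}.
\]

\emph{Step 3: decoupling to that scale.} Apply \eqref{split} to $f-f'$ and put $\rho = 2^t$. By \eqref{sparse}, $\phi_\tau*1_U \lsm 2^{2\eta L}\rho^{-d-2}$. Cauchy--Schwarz then gives
\[
2^{48L}\int_U\Big|\sum_\tau P_\tau b_\tau\Big|^2 \lsm 2^{48(L-L')+2\eta L}\rho^{-2}D^pV \leq V,
\]
so the truncation of this term is acceptable.

To treat $\sum u_\tau$, let $X$ be a maximal $2\rho$-separated subset of $U'$. Then
\begin{equation}\label{pack}
\#(X \cap B(x,2^j\rho)) \lsm 2^{j/4d} \qquad (0 \leq j \leq 2L-2).
\end{equation}
To see this, choose $y \in X \cap B(x,2^j\rho)$ with $|U \cap B(y,\rho)|$ least. The balls of radius $\rho$ about these points of $X$ are disjoint and lie in $B(y,2^{j+2}\rho)$, and $t$ is good for $y$.

For $x \in X$ let $m_\tau(x) = \#(X \cap (x+2\tau^*))$. Let $j \geq 0$ be least such that all the points counted lie in $B(x,2^j\rho)$. Then $j \leq L+O(1)$ and $m_\tau(x) \lsm 2^{j/4d}$. The farthest point confines $c_\tau$ to a ball of radius $O(2^{-j})$, whose $\nu$-measure is $O(\Omega2^{-j/2})$. So \eqref{pack} gives
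\[
\sum_\tau\nu(\tau)m_\tau(x)^{d/2} \lsm \Omega\sum_{j \geq 0}2^{j/8}\,2^{j/4d}\,2^{-j/2} \lsm \Omega.
\]
By \eqref{ST} and H\"older's inequality,
\[
\int_{U'}\Big|\sum_\tau u_\tau\Big|^p \lsm \Omega^{2/d}\sum_\tau\nu(\tau)^{-2/d}\rho^{d+2}\sum_{x \in X}\frac{\phi_\tau*|u_\tau|^p(x)}{m_\tau(x)}.
\]
The sum of $1/m_\tau(x)$ over any translate of $\tau^*$ is at most $1$. The right side is therefore
\[
\lsm \Omega^{2/d}\sum_\tau\nu(\tau)^{-2/d}\|u_\tau\|_p^p \lsm \Omega^{2/d}|\nu|K(L')^pV \leq K(L')^pV.
\]
This proves Proposition \ref{rec}. The rest of the paper proves Theorem \ref{inverse}.

\section{Pruning at many scales for the proof of Theorem \ref{inverse}}\label{sec:prune}
The hypotheses force $|\nu| \gap 1$, so we may assume $|\nu|=1$. Put $s := q/2 \leq 2$ and $N := 3d+1$. Let $C_*$ be a large constant, to be chosen in Section \ref{sec:flags}, and fix a large integer $J$. With $\Delta = 2L/J$, define
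\[
\gamma_0 := 0, \qquad \gamma_j := C_*^{j-N}\Delta \quad (1 \leq j \leq N), \qquad \gamma_j := (j-N+1)\Delta \quad (N \leq j \leq J),
\]
\[
\Delta_j := \gamma_{j+1}-\gamma_j, \qquad \lambda_j := \alpha2^{-d\gamma_j/2}, \qquad V_j := \lambda_j^{-q}V = 2^{ds\gamma_j}V_0, \qquad A_j := 10n(J+1-j).
\]

\subsection{The construction}
For $j = J,J-1,\dots,0$ we construct a scale $t_j$, a family $\mc T_j$ of cubes of that scale (the cubes of \emph{level} $j$), and nonempty sets $Y_\tau$ for $\tau \in \mc T_j$. The weights
\[
w_\tau(x) := \Big(1+\inf_{y \in Y_\tau}\|x-y\|_\tau\Big)^{-A_j}
\]
are $(\tau,A_j)$-tempered. For $j \geq 1$ we also construct new functions $f_\tau$ with Fourier support in $\Box_\tau$. After $U$ is replaced by a subset of measure $\gap|U|$, we shall have
\begin{equation}\label{induct}
\int w_\tau \lap V_j, \qquad |f_\tau| \lsm \lambda_j\nu(\tau)^{1/2}w_\tau, \qquad \Big|\sum_{\tau \in \mc T_j}f_\tau\Big| \gap \alpha \text{ on } U.
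\end{equation}
The original $f_\theta$ form level $J+1$, with $\lambda_{J+1} = 1$.

Suppose that level $j+1$ is given. For a coarser cube $\sigma$, let $F_\sigma$ be the sum of the functions of level $j+1$ inside $\sigma$. Decoupling gives $\|F_\sigma\|_q^q \lap \nu(\sigma)^sV$.

\emph{The scale.} For $j=0$ take $t_0 = 0$. For $j \geq 1$, let $b_\sigma$ be the restriction of $F_\sigma$ to $\{|F_\sigma|>\lambda_j\nu(\sigma)^{1/2}\}$, and let $B_t$ be the sum of $P_\sigma b_\sigma$ over cubes of scale $t$. Then $B_{t_{j+1}-1} = 0$, while $B_0 = F_{[0,1)^d}+O(\lambda_j)$. So there is $t_j \leq t_{j+1}-2$ such that $|B_{t_j}-B_{t_j+1}| \gap \alpha$ on a subset of $U$ of measure at least $|U|/T$.

Let $\tau$ have scale $t_j$, and let $\sigma$ run over its $2^d$ subcubes of the next scale. We have $B_{t_j}-B_{t_j+1} = \sum_\tau P_\tau h_\tau$, where
\[
h_\tau := b_\tau-\sum_\sigma P_\sigma b_\sigma = \sum_\sigma P_\sigma(F_\sigma-b_\sigma)-(F_\tau-b_\tau).
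\]
These two expressions show that
\begin{equation}\label{hbound}
\|h_\tau\|_1 \lap \lambda_j\nu(\tau)^{1/2}V_j, \qquad \|h_\tau\|_\infty \lsm \lambda_j\nu(\tau)^{1/2}, \qquad |h_\tau|^2 \lsm \sum_\sigma\phi_\tau*|F_\sigma|^2.
\end{equation}
From here on $\phi_\tau$ has exponent $A_j$.

\emph{The children.} For a family $\mc G$ of level $j+1$ cubes inside $\tau$, put
\[
g[\mc G] := \frac{1}{\lambda_j^2\nu(\tau)}\sum_\sigma\phi_\tau*\Big|\sum_{\tau' \in \mc G,\,\tau' \subset \sigma}f_{\tau'}\Big|^2, \qquad m[\mc G] := \sum_{\tau' \in \mc G}\frac{\nu(\tau')}{\nu(\tau)}.
\]
Note that $g^{1/2}$ is subadditive under disjoint unions. For $j<J$ also put $W[\mc G] := \sum_{\tau' \in \mc G}\nu(\tau')w_{\tau'}/\nu(\tau)$. With $\bar s = (d+1)/(d-1)$, we have
\begin{align}
\int g[\mc G]^s &\lap V_j, \label{E1}\\
\int g[\mc G]^{\bar s} &\lap m[\mc G]\,2^{-2\Delta_j/(d-1)}V_j \quad \text{if $\mc G$ lies in a slab of thickness $O(2^{-t_{j+1}})$}, \label{E2}\\
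\int g[\mc G]^{s_0}W[\mc G]^{1-s_0} &\lap m[\mc G]\,V_{j+1}, \label{E3}
\end{align}
the last two for $j<J$. Here \eqref{E1} is decoupling at exponent $q$. For \eqref{E2}, move the slab to $\{|\xi_d| \lsm 2^{-t_{j+1}}\}$, apply Theorem \ref{main} in dimension $d-1$ for each fixed $x_d$, and use Minkowski's inequality and $d(\bar s-s) \geq 2/(d-1)$. For \eqref{E3}, use Jensen's inequality and Lemma \ref{weighted} with $\omega_{\tau'} = \nu(\tau')w_{\tau'}$. The convolution with $\phi_\tau$ is harmless because $A_j>A_{j+1}+n$.

Let $\mc G_0$ be the family of all level $j+1$ cubes in $\tau$. Let $\vep \to 0$, with $\vep \gap 1$, be chosen below. If $j=J$, put $g_\tau = g[\mc G_0]$ and $Y_\tau = \{g_\tau \geq \vep\}$.

If $j<J$, first remove from $\mc G_0$ the cubes with $\nu(\tau')>\vep^{-2}2^{-d\Delta_j}\nu(\tau)$. There are at most $\vep^22^{d\Delta_j}$ of them, so their function $g$ is $O(\vep^2)$ by Cauchy--Schwarz. Then keep removing subfamilies that lie in a slab of thickness $2^{-t_{j+1}}$ and have $m \geq 2^{-\kappa\Delta_j}$, until there are none. This happens at most $2^{\kappa\Delta_j}$ times. If $\kappa = \kappa(d)>0$ is small, \eqref{E2} shows that the union of these subfamilies has $\int g^{\bar s} \lap 2^{-c\Delta_j}V_j$. The cubes that remain are the \emph{children} $\mc C(\tau)$ of $\tau$. Put
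\[
g_\tau := g[\mc C(\tau)], \qquad Y_\tau := \{g_\tau \geq \vep/9\} \cap \{W[\mc C(\tau)] \geq 2^{-C\Delta_j}\}.
\]
If $C$ is large, these bounds and \eqref{E3} give
\begin{equation}\label{exc}
|\{g[\mc G_0] \geq \vep\}\setminus Y_\tau| \lap 2^{-c\Delta_j}V_j.
\end{equation}

\emph{The new functions.} Let $\mc T_j$ consist of the $\tau$ with $Y_\tau \neq \emptyset$. Since $g_\tau$ is tempered, \eqref{E1} gives $\int w_\tau \lsm |Y_\tau+\tau^*| \lap V_j$. For $j \geq 1$ set $f_\tau := P_\tau(h_\tau1_{Y_\tau})$. By \eqref{hbound}, \eqref{exc} and decoupling,
\[
\Big\|\sum_\tau P_\tau(h_\tau1_{Y_\tau^c})\Big\|_q^q \lap \vep^{1/2}V,
\]
with a loss that does not depend on $\vep$. If $\vep$ is small enough, Chebyshev's inequality shows that this error is negligible on most of $U$. This gives \eqref{induct}. For $j=0$ choose $\vep$ so that $U \subset \{g[\mc G_0] \geq \vep\}$. Then \eqref{exc} gives $|Y_{[0,1)^d}| \gap V_0$.

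\subsection{Properties of the construction}
So far $J$ has been fixed. By a diagonal argument we now let $J \to \infty$ so slowly that all losses that arise, including powers of $T$ and constants depending on $J$, have product $2^{o(\gamma_1)}$. In this subsection and in Section \ref{sec:concave}, $\lap$ refers to this smaller loss unless we say otherwise.

\emph{Descendants} are defined by repeatedly passing to children. For $\tau \in \mc T_i$ and $j \geq i$ put
\[
W_\tau^j := \sum_{\tau'}\frac{\nu(\tau')}{\nu(\tau)}w_{\tau'},
\]
summed over the descendants of $\tau$ of level $j$. Then $W^j_\tau \leq 1$ and $\int W_\tau^j \lap V_j$. Call $\tau \in \mc T_i$ a \emph{root} if $\int w_\tau^q \gap V_i$. Every level has a root, by \eqref{induct} and decoupling. To \emph{start from level $i$} means to rescale a root to $[0,1)^d$, normalize $\nu$ on it, keep only its descendants, and renumber the levels so that $t_0 = \gamma_0 = 0$. We then write $W^j$ for $W^j_{[0,1)^d}$.

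\begin{lem}\label{props}
Let $\tau \in \mc T_i$ and $i \leq j \leq k \leq J$.
\begin{enumerate}[(a)]
\item Each descendant of $\tau$ of level $k$ has mass $\lap 2^{-d(\gamma_k-\gamma_i)}\nu(\tau)$. Those lying in a slab of thickness $O(2^{-t_k})$ have total mass $\lap 2^{-\kappa(\gamma_k-\gamma_i)}\nu(\tau)$. Also $2^{t_k-t_i} \gap 2^{\gamma_k-\gamma_i}$.
\item $W_\tau^j \lap 2^{C(\gamma_k-\gamma_j)}W_\tau^k$.
\item If $\Phi \geq 0$ is a Schwartz function with Fourier support in $\{|\xi| \lsm 2^{-t_k}\}$, then
\[
\Phi*W_\tau^j \lap 2^{-d(\gamma_k-\gamma_j)}\,\Phi*W_\tau^k.
\]
In particular $w_\tau$ has average $\lap 2^{-d(\gamma_k-\gamma_i)}$ on every disc or ball of radius $\gtrsim 2^{t_k}$.
\item Start from any level and tile $\R^n$ by cubes $Q$ of side $4^{t_j}$. For $\tau'$ of level $j$ let $a_{\tau'}(Q) := (|Q|^{-1}\int_Qw_{\tau'}^q)^{1/s}$, and let $a(Q) := \sum\nu(\tau')a_{\tau'}(Q)$. Then $\sum_Q|Q|a(Q)^s \gap V_j$.
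\end{enumerate}
\end{lem}
\begin{proof}
It is enough to compare a cube $\tau$ of level $l<J$ with its children and iterate. Both $g_\tau$ and $W^{l+1}_\tau$ are $(\tau,A_l)$-tempered, so the definition of $Y_\tau$ gives
\begin{equation}\label{dom}
w_\tau \lap g_\tau, \qquad w_\tau \lap 2^{C\Delta_l}W_\tau^{l+1}.
\end{equation}
This proves (b). The mass bounds in (a) hold by construction. The last part of (a) follows from $g_\tau \lap \#\mc C(\tau)2^{-d\Delta_l}$, which is Cauchy--Schwarz.

If $\widehat\Phi$ is supported in $\{|\xi| \lsm 2^{-t_{l+1}}\}$, then for each child $\tau'$ the function $\Phi*(f_{\tau'}\overline{f_{\tau''}})$ vanishes for all but $O(1)$ children $\tau''$. As $\phi_\tau*w_{\tau'} \lap w_{\tau'}$, we get
\begin{equation}\label{low}
\Phi*g_\tau \lap 2^{-d\Delta_l}\,\Phi*W_\tau^{l+1}.
\end{equation}
With \eqref{dom} this proves (c).

For (d), define $a_\tau(Q)$ by the same formula at all levels up to $j$. By \eqref{dom}, Minkowski's inequality and localized decoupling,
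\[
a_\tau(Q) \lap 2^{-d\Delta_l}\sum_{Q'}c_{Q-Q'}\sum_{\tau' \in \mc C(\tau)}\frac{\nu(\tau')}{\nu(\tau)}a_{\tau'}(Q'),
\]
where $c_{Q-Q'}$ is a summable function of the displacement that does not depend on $\tau$. Iterate and take $\ell^s$ norms in $Q$. This gives $V_0 \lap 2^{-ds\gamma_j}\sum_Q|Q|a(Q)^s$.
\end{proof}

\section{The spacing of the scales}\label{sec:spacing}
Theorem \ref{inverse} rests on the following proposition, which says that the last inequality of Lemma \ref{props}(a) is essentially an equality.

\begin{prop}\label{spacing}
We have $q_* = p$. Along a subsequence, $t_j-t_N = \gamma_j+o(L)$ uniformly over all $j \geq N$ with $\gamma_j \leq 3L/2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{inverse}]
Here $\lap$ allows losses $2^{o(L)}$. Since $\gamma_N = o(L)$, Lemma \ref{props}(b) gives $\int(W^N)^2 \gap V_0$. Each weight of level $N$ has integral $\lap V_0$. So the pairs $\tau,\tau'$ of level $N$ descendants of $[0,1)^d$ with $\int w_\tau w_{\tau'} \gap V_0$ have $\nu\times\nu$ measure $\gap1$.

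For such a pair there is a set $Z$ with $|Z| \gap V_0$ on which $w_\tau,w_{\tau'} \gap 1$. Let $\ell$, $\ell'$ be the axes of $\tau^*$, $\tau'^*$. By temperedness, $|Z+\ell|$ and $|Z+\ell'|$ are $\lap V_0$. Suppose that $|c_\tau-c_{\tau'}| \geq 2^{-t_N+\vep L}$ for a fixed $\vep \in (0,1)$. Then $\ell+\ell'$ contains a horizontal segment of length $2^{t_N+\vep L}$. By Lemma \ref{refine}, $w_\tau$ has average $\gap1$ on a translate of it. By temperedness, $w_\tau$ has average $\gap 2^{-(d-1)\vep L}$ on a disc of radius $2^{t_N+\vep L}$. But Lemma \ref{props}(c) and Proposition \ref{spacing} show that this average is $\lap 2^{-d\vep L}$, a contradiction.

Thus $|c_\tau-c_{\tau'}| \lap 2^{-t_N}$ for all these pairs. It follows that some cube of scale $t = t_N-o(L)$ has mass $\gap1$ and contains a descendant of level $N$. Every cube of level less than $J$ has a child, so we can follow descendants to level $J$ and then choose $\theta$ with $f_\theta \neq 0$. Lemma \ref{props}(a) gives $\psi_\theta(t_j) \geq d\gamma_j-o(L)$, and (a) follows.

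If $t = o(L)$, choose $j$ with $\gamma_j = L+o(L)$, so that $t_j = L+o(L)$. By \eqref{induct} and \eqref{ST}, the final set $U$ meets each ball of radius $2^{t_j}$ in measure $\lap 2^{(d+2)t_j}(\lambda_j/\alpha)^p \lap 1$. This is (b).
\end{proof}

\section{Concavity: Proof of Proposition \ref{spacing}}\label{sec:concave}
We state four lemmas and a projection estimate, deduce Proposition \ref{spacing}, and then prove the lemmas. In the first three lemmas we start from an arbitrary level, and $J$ denotes the last level.

\begin{lem}[High/low lemma]\label{hl}
If $1 \leq i<j$ and $t_j \geq 2t_i$, then $\min(\gamma_j,\gamma_J-\gamma_j) \leq C(\gamma_j-\gamma_i)$.
\end{lem}

Call cubes $\tau_1,\dots,\tau_n$ of level $1$ \emph{transverse} if they lie in no slab of thickness $C_22^{-t_1}$, where $C_2$ is a large constant depending only on $d$. Given such cubes, put
\[
M_j := \sup_\Psi\int\prod_{m=1}^n(\Psi*W^j_{\tau_m})^{1/d},
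\]
the supremum being over probability measures $\Psi$ on $\R^n$.

\begin{lem}\label{corner}
If $t_j \geq 2t_1$, then there are transverse cubes for which $M_j \geq 2^{-C\gamma_j}V_0$.
\end{lem}

\begin{lem}\label{inflate}
Fix transverse cubes, and let $1 \leq j \leq k$ with $t_k+t_1 \leq 2t_j$. There is a probability measure $\Psi$ such that the functions $G_m := 2^{d(\gamma_k-\gamma_j)}\Psi*W_{\tau_m}^j$ satisfy
\[
G_m \lap \Psi*W_{\tau_m}^k \leq 1, \qquad \int\prod_mG_m^{1/d} \gap 2^{n(\gamma_k-\gamma_j)}M_j.
\]
Consequently $M_j \lap 2^{-n(\gamma_k-\gamma_j)}M_k$ and $M_j \lap 2^{-(\gamma_k-\gamma_j)}V_j$.
\end{lem}

\begin{lem}\label{flags}
In the original numbering, there is $i<N$ with $t_N-t_i \geq 2(t_{i+1}-t_i)$.
\end{lem}

The next statement does not refer to the construction. In it, $\lap$ means a loss of $2^{o(L)}$ for its own parameter $L$.

\begin{prop}\label{proj}
Let $\delta \to 0$, $\log\log\delta^{-1} = o(L)$ and $L/\log\delta^{-1} \to \beta$. Let $\nu$ be a finitely supported measure of mass at most $1$ on vectors $v \in \R^n$ with $1 \leq |v| \lsm 1$. Let $A \neq \emptyset$ and $Y_v$ be finite unions of cubes of the $\delta$-grid, and put $Y_v^+ := Y_v+[-1,1]v$. Suppose that for a fixed $\kappa>0$, uniformly in $0 \leq a \leq 1$,
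\begin{enumerate}[(i)]
\item $\nu\{|v\cdot e| \leq \delta^a\} \lap 2^{-\kappa aL}$ for every unit vector $e$;
\item $Y_v^+$ has density $\lap 2^{-d(1-a)L}$ in every ball of radius $\delta^a$;
\item $|Y_v^+| \lap 2^L|A|$ for every $v$, and $\nu\{v : x \in Y_v\} \gap 1$ for every $x \in A$.
\end{enumerate}
Then $\beta \geq 1$.
\end{prop}

\subsection{The limiting profile}
Let $j(x)$ be the first $j \geq N$ with $\gamma_j \geq xL$. Put $x_1 = 3/2+c$, with $c$ small, and $S = t_{j(x_1)}-t_N$. Pass to a subsequence along which $L/S$ converges and
\[
\mathsf t(x) := \lim\,(t_{j(x)}-t_N)/S
\]
exists for all $x \in [0,x_1]$. The function $\mathsf t$ is nondecreasing. Lemma \ref{hl}, starting from level $N$, gives $\mathsf t(3/2) \geq 1/2$.

Combine Lemma \ref{corner} with the last inequality of Lemma \ref{inflate}, starting from level $i$. In the original numbering, we find a constant $C$ such that
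\begin{equation}\label{double}
t_j-t_i \geq 2(t_{i+1}-t_i) \text{ and } \gamma_k-\gamma_i \geq C(\gamma_j-\gamma_i) \implies t_k-t_{i+1}>2(t_j-t_{i+1}).
\end{equation}
For the $i$ of Lemma \ref{flags}, the first condition holds for all $j \geq N$. Iterating \eqref{double} shows that $\mathsf t(x) \to 0$ as $x \to 0$. If $x>0$ is a point of continuity of $\mathsf t$ and $i = j(x)$, then $t_{i+1}-t_i = o(S)$. So \eqref{double} gives
\[
\mathsf t(x+2C(y-x))-\mathsf t(x) \geq 2(\mathsf t(y)-\mathsf t(x))
\]
whenever $y>x$ and the left side is defined. Letting $x$ and $y$ approach a point from opposite sides excludes a jump there. Letting $x \uparrow y$ shows that no maximal interval of constancy can begin at a point $y>0$. Hence $\mathsf t$ is continuous on $[0,x_1)$, vanishes on some $[0,x_*]$ with $x_*<3/2$, and increases strictly after that. Let $\Gamma$ be its inverse on $(0,\mathsf t(x_1-))$.

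Fix $u$ in this interval, put $\Gamma_u(a) = \Gamma(u+a)-\Gamma(u)$, and start from level $j(\Gamma(u))$. Now $t_1 = o(S)$. For each admissible $a>0$ there is a level $j_a$ with
\[
t_{j_a} = aS+o(S), \qquad \gamma_{j_a} = \Gamma_u(a)L+o(L).
\]
Given $\vep>0$, apply Lemma \ref{corner} at a level $j_{a_0}$ with $a_0<a$ and $\Gamma_u(a_0) \leq \vep$. Then apply Lemma \ref{inflate} finitely many times, increasing $a_0$ by a factor less than $2$ each time. We obtain
\begin{equation}\label{Mlower}
M_{j_a} \geq 2^{(n\Gamma_u(a)-O(\vep))L}V_0.
\end{equation}
Compare this with the last inequality of Lemma \ref{inflate} for $k = j_b$, and let $b \uparrow 2a$ and $\vep \to 0$. The result is
\[
\Gamma_u(2a) \leq (dq_*/2-d)\,\Gamma_u(a) \leq 2\Gamma_u(a).
\]
So $\Gamma$ is concave. It is strictly increasing, so its derivative is positive wherever it exists. Letting $a \to 0$ at such a point gives $dq_*/2-d = 2$, that is, $q_* = p$.

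\subsection{The slope}
Let $\Gamma$ be differentiable at $u$, and put $\beta = \Gamma'(u)\lim L/S$. Lemma \ref{props}(a) gives $\beta \leq 1$. We show that $\beta \geq 1$.

Take $k = j_a$, $j = j_{a/2+a^2}$ and $\vep = a^2$, and let $a \to 0$ slowly. Put $L' = \gamma_k$ and $\delta = 2^{-t_k}$. Then $L'/\log\delta^{-1} \to \beta$ and $\log T = o(L')$. Uniformly for $0 \leq b \leq 2$, there is a level with scale $(b+o(1))t_k$ and $\gamma = (b+o(1))L'$. For the rest of this subsection $\lap$ allows losses $2^{o(L')}$.

By \eqref{Mlower} at level $j$, the functions of Lemma \ref{inflate} satisfy
\[
\int G_m \lap 2^{nL'}V_0, \qquad \int\prod_mG_m^{1/d} \gap 2^{nL'}V_0.
\]
By H\"older's inequality, the set $\{G_1 \leq \sigma\}$ contributes $\lap \sigma^{1/d}2^{nL'}V_0$ to the second integral. Hence $\Psi*W_{\tau_1}^k \gap 1$ on a set of measure $\gap 2^{nL'}V_0 \gap 2^{-L'}V_k$.

Shrink space by the factor $4^{t_k}$, and let $A$ be the union of the $\delta$-cubes that meet this set. For a level $k$ descendant $\tau$ of $\tau_1$, give $v = v_\tau$ the mass $\nu(\tau)/\nu(\tau_1)$. Let $Y_v$ be the union of the $\delta$-cubes that meet $\{\Psi*w_\tau \geq \sigma\}$, with $\sigma \gap 1$ sufficiently small. By temperedness $\Psi*w_\tau \gap 1$ on $Y_v^+$. This gives hypothesis (iii) of Proposition \ref{proj}, and Lemma \ref{props}(a), (c) give (i), (ii). Therefore $\beta = 1$.

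It follows that $\lim L/S>0$ and that $\mathsf t(x) = (x-x_*)\lim L/S$ for $x_* \leq x<x_1$. Lemma \ref{props}(a) forces $x_* = 0$. Monotone functions that converge to a continuous limit do so uniformly on compact intervals, so Proposition \ref{spacing} follows.

\subsection{Proof of Lemma \ref{hl}}
Use Lemma \ref{props}(d) at level $i$. The cubes $Q$ have side $4^{t_i} \leq 2^{t_j}$. So Lemma \ref{props}(b) and temperedness give
\begin{equation}\label{aW}
a_\tau(Q) \leq 2^{C(\gamma_j-\gamma_i)}\inf_QW_\tau^j
\end{equation}
for $\tau$ of level $i$. Hence $V_j \leq 2^{C(\gamma_j-\gamma_i)}\int(W^j)^s$. It is now enough to prove
\begin{equation}\label{hlgoal}
\int(W^j)^s \lap (2^{-c\gamma_j}+2^{-c(\gamma_J-\gamma_j)})V_j.
\end{equation}

For $j \leq l<J$ let $g_l = \sum\nu(\tau)g_\tau$, summed over level $l$. By \eqref{dom}, $W^l \lap g_l$. Split $g_l = g_l^{\rm lo}+g_l^{\rm hi}$ smoothly at frequency $2^{-t_{l+1}}$. By \eqref{low} and temperedness, $|g_l^{\rm lo}| \lap 2^{-d\Delta_l}W^{l+1}$.

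On the support of $\widehat{g_\tau}$ we have $|\zeta| \lsm 1$ and $|\zeta\cdot v_\tau| \lsm 2^{-t_l}|\zeta|+4^{-t_{l+1}}$. For dyadic $r \gtrsim 2^{-t_{l+1}}$, the part of $g_\tau$ at frequency $r$ is therefore $\Pi_\tau g_\tau$, where $\Pi_\tau$ is a smooth multiplier supported in
\[
\{|\zeta| \sim r,\ |\zeta\cdot v_\tau| \lsm 2^{-t_l}r\}
\]
whose kernel has $L^1$ norm $O(1)$. For fixed $\zeta$, the $\tau$ for which this set contains $\zeta$ lie in a slab of thickness $O(2^{-t_l})$. Consider the map $(h_\tau) \mapsto \sum\nu(\tau)\Pi_\tau h_\tau$ on functions of $(\tau,x)$, with measure $\nu\times dx$. Its norm is $O(1)$ on $L^1$, and $\lap 2^{-\kappa\gamma_l/2}$ on $L^2$ by Plancherel and Lemma \ref{props}(a). Interpolate, use \eqref{E1}, and sum over the $O(T)$ values of $r$. We get $\|g_l^{\rm hi}\|_s^s \lap 2^{-\kappa(s-1)\gamma_l}V_l$.

Iterating in $l$ gives
\[
W^j \lap \sum_{l=j}^{J-1}2^{-d(\gamma_l-\gamma_j)}|g_l^{\rm hi}|+2^{-d(\gamma_J-\gamma_j)}.
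\]
Where the sum dominates, we obtain the first term of \eqref{hlgoal}. Where the constant dominates, we use $\int W^j \lap V_j$ and obtain the second. \qed

\subsection{Proof of Lemma \ref{corner}}
Let $\mu$ be a probability measure on $\R^d$ that gives mass at most $1/(2n+2)$ to each slab of thickness $(2n+1)h$. We claim that $n$ independent samples from $\mu$ lie in no slab of thickness $h$ with probability $\gtrsim1$. Indeed, among $n+1$ samples, one is an affine combination of the others with coefficients in $[-1,1]$. If those $n$ lie in a slab of thickness $h$, then it lies in the concentric slab of thickness $(2n+1)h$. So the probability that every $n$ of the samples lie in such a slab is at most $1/2$, which proves the claim.

Use Lemma \ref{props}(d) at level $1$, and let $h = C_22^{-t_1}$. Discard each $Q$ for which the measure $\nu(\tau)a_\tau(Q)/a(Q)$ on the centers fails the hypothesis of the claim. For such $Q$, H\"older's inequality and Lemma \ref{props}(a) give
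\[
a(Q)^s \lap 2^{-\kappa(s-1)\gamma_1}\sum_\tau\nu(\tau)a_\tau(Q)^s,
\]
so these cubes contribute negligibly to $\sum|Q|a(Q)^s$. By \eqref{aW}, $\sum|Q|a(Q) \leq 2^{C\gamma_j}V_1$. So we may also discard the $Q$ with $a(Q) \leq 2^{-C'\gamma_j}$, if $C'$ is large.

Since $a(Q) \leq 1$, the remaining cubes have total volume $\gap V_1$. On each of them the sum of $\prod_m\nu(\tau_m)a_{\tau_m}(Q)$ over transverse tuples is $\gtrsim a(Q)^n$. By \eqref{aW}, one transverse tuple has $\int\prod_mW_{\tau_m}^j \geq 2^{-C\gamma_j}V_0$. As $W^j_{\tau_m} \leq 1$, the lemma follows. \qed

\subsection{Proof of Lemma \ref{inflate}}
Let $Q = \{\sum u_mv_{\tau_m} : |u_m| \leq 4^{t_j}\}$. By transversality, $Q$ contains a disc about the origin of radius $\gtrsim 2^{2t_j-t_1} \geq 2^{t_k}$. Choose a Schwartz probability density $\Phi \gtrsim |Q|^{-1}1_{CQ}$ whose Fourier support lies in the polar body of $Q$, and hence in $\{|\xi| \lsm 2^{-t_k}\}$. Let $\Psi_0$ attain half of $M_j$, and put $\Psi = \Phi*\Psi_0$. Lemma \ref{props}(c) gives the first inequality.

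Let $\tau$ be a level $j$ descendant of $\tau_m$. In the basis $v_{\tau_1},\dots,v_{\tau_n}$, the vector $v_\tau$ is within $O(1/C_2)$ of the $m$th unit vector. On any translate of $CQ$, the tempered function $\Psi_0*w_\tau$ is comparable to a function constant along $v_\tau$. Apply Theorem \ref{MK} in this basis to each tile of a tiling by $Q$. Summing,
\[
\int\prod_m(\Psi_0*W_{\tau_m}^j)^{1/d} \lap \int\prod_m(\Psi*W^j_{\tau_m})^{1/d}.
\]
This is the second inequality. The bound by $M_k$ follows from the first two. For the bound by $V_j$, estimate $G_1$ in $L^\infty$ and the other $d$ functions in $L^1$. \qed

\subsection{Proof of Lemma \ref{flags}}\label{sec:flags}
Put $r_j = t_N-t_j$, and suppose for a contradiction that $r_{j+1}<r_j/2$ for all $j<N$. For $l = 0,\dots,d$ and $j = 3l$, we find a cube $\tau \in \mc T_j$, a set $Z$, a horizontal subspace $E$ of dimension $l$, and $2l$ centered segments $\ell$ such that
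\[
|Z| \gap 2^{-C\gamma_j}V_0, \qquad w_\tau \gap 2^{-C\gamma_j} \text{ on } Z, \qquad |Z+\ell| \lap 2^{C\gamma_j}V_0,
\]
and such that the sum of the segments contains the ball of radius $c2^{t_N+r_j}$ in $E$. The constants will not depend on $C_*$. For $l=0$ take $Z = Y_{[0,1)^d}$.

Given these for some $l<d$, choose a horizontal unit vector $e \perp E$. Sort the children $\tau'$ of $\tau$ into groups $\mc G_m$ according to $m = \lfloor 2^{t_{j+1}}e\cdot c_{\tau'}/10d\rfloor$. Call $x \in Z$ \emph{narrow} if for some $m$,
\[
\sum_{|m'-m| \geq 2}W[\mc G_{m'}](x) \leq 2^{-C'\Delta_j}.
\]
The indices in this sum form $O(T)$ dyadic blocks, and $g_\tau \gap 2^{-C\gamma_j}$ on $Z$ by \eqref{dom}. So at a narrow point either a single group has $g \gap 2^{-C\gamma_j}$, or a dyadic block of groups has both $g \gap 2^{-C\gamma_j}$ and $W \leq 2^{-C'\Delta_j}$. Sum \eqref{E2} over groups and \eqref{E3} over blocks. If $C'$ is large, the narrow points have measure $\lap 2^{C\gamma_j-c\Delta_j}V_0$. This is less than $|Z|/2$ if $C_*$ is large.

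At the other points, $\sum_{|m-m'| \geq 2}W[\mc G_m]W[\mc G_{m'}] \geq 2^{-2C'\Delta_j}$. Lemma \ref{props}(b) and averaging give descendants $\sigma,\sigma'$ of $\tau$, of level $j+3$, with
\[
|e\cdot(c_\sigma-c_{\sigma'})| \geq 2^{-t_{j+1}}, \qquad \int_Zw_\sigma w_{\sigma'} \geq 2^{-C\gamma_{j+3}}|Z|.
\]
Replace $Z$ by its subset where $w_\sigma w_{\sigma'} \geq \frac122^{-C\gamma_{j+3}}$, replace $\tau$ by $\sigma$, and add the axes of $\sigma^*$ and $\sigma'^*$ to the segments. Temperedness and \eqref{induct} give the bound on $|Z+\ell|$.

The sum of the two new segments contains $[-1,1]h$, where $h = 4^{t_{j+3}}(v_\sigma-v_{\sigma'})$ is horizontal. Since $r_{j+1} \geq 4r_{j+3}$,
\[
\operatorname{dist}(h,E) \geq 2^{t_N+r_{j+1}-2r_{j+3}} \geq 2^{t_N+r_{j+3}}, \qquad |h| \lsm 2^{r_j-r_{j+1}}\operatorname{dist}(h,E).
\]
The multiple of $h$ at distance $2^{t_N+r_{j+3}}$ from $E$ thus has length $\lsm 2^{t_N+r_j}$. After multiplying by a small constant, its component in $E$ can be cancelled using the old segments. So we may replace $E$ by $E+\R h$, and the step is complete.

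When $l=d$, the segments sum to a set containing a disc of radius $c2^{t_N}$. By Lemma \ref{refine}, $w_\tau$ has average $\gap 2^{-C\gamma_{3d}}$ on a translate of this disc. Lemma \ref{props}(c) shows that the average is $\lap 2^{-d\Delta_{3d}}$. This is a contradiction for large $C_*$. \qed

\section{Sums and products: Proof of Proposition \ref{proj}}\label{sec:sp}
Suppose that $\beta<1$. Throughout this section $\lap$ allows losses $2^{o(L)}$. When $\beta=0$, a factor $\delta^{-o(1)}$ need not be such a loss.

\subsection{Choosing coordinates}
By (iii), the integral of $|A \cap Y_{v_1} \cap \dots \cap Y_{v_n} \cap Y_v|$ with respect to $\nu^{n+1}$ is $\gap|A|$. By (i), we may restrict to tuples in which every $n$ vectors have determinant at least $\delta^{o(1)}$ in absolute value. Fix $v_1,\dots,v_n$ for which the integral in $v$ is $\gap|A|$, and put $A' = A \cap \bigcap_iY_{v_i}$.

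Pigeonhole the signs and dyadic sizes of the coordinates of $v$ in the basis $(v_i)$. This costs $O((\log\delta^{-1})^n) \lap 1$. We can then choose multiples $e_i$ of $v_i$ such that each remaining $v$ equals $\delta^{-o(1)}\sum v^ie_i$ with all $v^i \in [1,2]$. We can also arrange that the parallelepiped $Q$ spanned by the $e_i$ has diameter at most $1/10$ and contains a ball of radius $\delta^{o(1)}$.

Consider a translate of $\delta^aQ$. If $A'$ has density $\sigma$ in it and $Y_{v_i}^+$ has density $\sigma_i$, then $\sigma^d \leq \prod\sigma_i$ by the Loomis--Whitney inequality. So (ii) gives
\begin{equation}\label{frost}
\sigma \lap 2^{-n(1-a)L}.
\end{equation}
The same inequality gives $\sigma \leq \sigma^{1/n}\max\sigma_i$. Tile space by $Q$. By (iii), the tiles with $\sigma \leq \vep2^{-nL}$ contain a part of $A'$ of measure $\lap \vep^{1/n}|A|$. So there is a tile, which we translate to $Q$, such that
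\[
A_v := A' \cap Y_v \cap Q \quad \text{satisfies} \quad |A_v| \gap 2^{-nL}|Q|
\]
for a set of $v$ of measure $\gap1$. Restrict $\nu$ to this set and normalize it.

If $\beta>0$, apply Theorem \ref{He} to $A' \cap Q$, with dimension parameter $n(1-\beta)$. Its hypotheses follow from \eqref{frost} and (i). But (ii) gives $\mc N_\delta(\pi_vA_v) \leq \delta^{-d(1-\beta)-o(1)}$ for every $v$, a contradiction. From now on $\beta=0$.

\subsection{A set that many dilations nearly preserve}
Use coordinates in which $Q = [0,1]^n$. Then $|A' \cap Q| \lap 2^{-nL} \lap |A_v|$. By (ii), adding a unit segment parallel to some $e_i$ to $A' \cap Q$, or one parallel to $v$ to $A_v$, produces a set of measure $\lap 2^{-dL}$.

Apply Lemma \ref{refine} to $A' \cap Q$ with the directions $e_j$, $j \neq i$, and with $\sigma \gap 2^{-L}$ sufficiently small. All but a negligible part of $A' \cap Q$ lies on hyperplanes $\{x_i = u\}$ in which this set has $d$-dimensional measure $\gap 2^{-dL}$. These $u$ form a set $X_i$ with $|X_i| \lap 2^{-L}$. Now apply the lemma to $A_v$ with the directions $v,e_3,\dots,e_n$. On all but a negligible part of $A_v$, the form
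\[
x_1-w(v)x_2, \qquad w(v) := v^1/v^2,
\]
takes values in a set of measure $\lap 2^{-L}$. The same is true for every other pair of coordinates.

The grid intervals of length $\delta^{1/2}$ in which $X_i$ has density above $2^{-L/4}$ have total length $\lap 2^{-3L/4}$. By \eqref{frost}, the product of these $n$ unions contains a part of $A'$ of measure $\lap 2^{-5nL/4}$, which is negligible. We pigeonhole a coordinate, call it the first, and shrink $X_1$. Then
\begin{equation}\label{jump}
X_1 \text{ has density } \lsm 2^{-L/4} \text{ in every interval of length } \delta^{1/2}.
\end{equation}
For a set of $v$ of measure $\gap1$, the surviving part of $A_v$ projects to a subset of $X_1\times X_2$ of measure $\gap 2^{-2L}$, on which $x_1-w(v)x_2$ takes values in a set of measure $\lap 2^{-L}$.

For compact $X,Y \subset \R$, write $X \asymp Y$ if $|X|$, $|Y|$ and $|X-Y|$ are all $2^{-L+o(L)}$. We use the standard sumset estimates in their forms for Haar measure \cite{Tao}. Ruzsa's inequalities say that $\asymp$ is transitive, and that $X \asymp Y_1,\dots,X \asymp Y_m$ implies $|X \pm Y_1 \pm \dots \pm Y_m| \lap 2^{-L}$ for fixed $m$. The Balog--Szemer\'edi--Gowers theorem says that, in the situation of the last paragraph, there are compact sets $B_v \subset X_1$ and $C_v \subset X_2$ with $B_v \asymp w(v)C_v$.

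Apply Cauchy--Schwarz to the sets $B_v\times C_v \subset X_1\times X_2$. There is $v_0$ such that $|B_v \cap B_{v_0}|$ and $|C_v \cap C_{v_0}|$ are $\gap 2^{-L}$ for a set of $v$ of measure $\gap1$. For these $v$, with $B := B_{v_0}$,
\[
B \asymp B_v \asymp w(v)C_v \asymp w(v)C_{v_0} \asymp \frac{w(v)}{w(v_0)}B.
\]
Let $\mc W \subset [1/4,4]$ be the set of these ratios. The condition $|w(v)-u| \leq \delta^a$ implies $|v\cdot e| \leq \delta^{a-o(1)}$, in the original coordinates, for a unit vector $e$ depending only on $u$. So (i) shows that
\begin{equation}\label{Wsep}
\mc W \text{ has a $\delta^a$-separated subset with $\gap 2^{\kappa aL}$ elements} \qquad (0 \leq a \leq 1).
\end{equation}
Let $\mc R_m$ be the set of sums of at most $m$ signed products of at most $m$ elements of $\mc W$. Each such product $w$ satisfies $B \asymp wB$. Hence $|B+zB| \lap |B|$ for all $z \in \mc R_m$, when $m$ is fixed.

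\subsection{An upper bound}
We claim that for fixed $m$,
\begin{equation}\label{upper}
\text{every $\delta^{1/2}$-separated set $E \subset \mc R_m$ has $\#E \lap 2^L$.}
\end{equation}
Let $\mu = 1_B/|B|$. The image of $\mu\times\mu$ under $(b,b') \mapsto b+zb'$ is supported in $B+zB$. So for $z \in \mc R_m$,
\[
\int|\widehat\mu(\zeta)|^2|\widehat\mu(z\zeta)|^2\,d\zeta \gap |B|^{-1}.
\]
By \eqref{jump}, the range $|\zeta| \leq \delta^{-1/2}$ contributes only $O(2^{-L/4}|B|^{-1})$. For larger $|\zeta|$, the points $z\zeta$ with $z \in E$ are $1$-separated. As $\mu$ is supported in $[0,1]$, the Plancherel--P\'olya inequality gives $\sum_{z \in E}|\widehat\mu(z\zeta)|^2 \lsm |B|^{-1}$. Summing over $E$ gives $\#E\,|B|^{-1} \lap |B|^{-2}$, which is \eqref{upper}.

\subsection{Growth}
Say that $(x,a)$ is \emph{attained} if, along a subsequence and for some fixed $m$, there is a $\delta^{a+o(1)}$-separated set $E \subset \mc R_m$ with $\#E = 2^{xL+o(L)}$. Suppose that this holds with $x>0$ and $0<a \leq 1/5$. We show that
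\begin{equation}\label{grow}
(2x+\kappa y,\ a+y) \text{ is attained for some } y \in [0,a].
\end{equation}

Let $F$ be the set of quotients $(z_1-z_2)/(z_3-z_4)$ with $z_i \in E$ and $z_3 \neq z_4$. It contains $0$ and $1$. The largest gap of $F \cap [0,1]$ has length $g \geq (\#E)^{-4}$, and this is $\delta^{o(1)}$ because $\beta=0$. The numbers $u/2$ and $(u+1)/2$, for $u \in F \cap [0,1]$, leave no gap longer than $g/2$ in $[0,1]$. So one of them is at distance at least $g/4$ from $F$. Write it as $z'/z$, where $z = 2(z_3-z_4)$. Then $z,z' \in \mc R_{4m}$ and $|z'| \leq |z|$. Pass to a subsequence with $|z| = \delta^{y+o(1)}$, where $0 \leq y \leq a$.

By the choice of $z'/z$, the set $zE+z'E$ has $(\#E)^2$ elements, separated by $\delta^{a+y+o(1)}$. Its diameter is $O_m(|z|)$. By \eqref{Wsep}, there is $\mc W' \subset \mc W$ with $2^{\kappa yL+o(L)}$ elements that are separated by more than twice this diameter. The set $zE+z'E+\mc W'$ proves \eqref{grow}.

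By \eqref{Wsep}, the pair $(\kappa a_0,a_0)$ is attained for every small $a_0>0$. Starting there, apply \eqref{grow} until $x>2$ or $a>1/5$. Each step at least doubles $x$, so the process stops after boundedly many steps. Each step at most doubles $a$, and it increases $x/a$ by at least $\kappa/2$. If we stop because $a>1/5$, then
\[
x \geq \frac{\kappa}{10}\log\frac{1}{5a_0},
\]
which exceeds $2$ when $a_0$ is small. In either case we attain a pair with $x>2$ and $a \leq 2/5$. This contradicts \eqref{upper}, and completes the proofs of Proposition \ref{proj} and of Theorems \ref{inverse} and \ref{main}. \qed

\end{document}
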